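\documentclass[10pt]{article}
\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pf}{{\it Proof. }}
\newcommand{\eop}{$\square$\smallskip}

\title{Finitely presented subgroups of hyperbolic groups\\ with unsolvable decision problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\footnotesize
{\bf Abstract.}
We ask whether the classical decision problems are solvable for the finitely presented subgroups of a hyperbolic group. They are not. We construct a torsion-free hyperbolic group of cohomological dimension $3$ containing a finitely presented subgroup with unsolvable membership and conjugacy problems. We also obtain a hyperbolic group whose finitely presented subgroups have unsolvable isomorphism problem, and a residually finite hyperbolic group in which the inclusion of a proper finitely presented subgroup induces an isomorphism of profinite completions.
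}
\end{center}

Let $G$ be a hyperbolic group. Its word and conjugacy problems are solvable, and so is the membership problem for each of its quasi-convex subgroups. Arbitrary finitely generated subgroups behave differently. E.~Rips \cite{Ri} showed that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup. If the quotient has unsolvable word problem, membership in the kernel is undecidable. However, the kernels obtained in this way are not finitely presented.

For finitely presented subgroups, undecidability is known in groups that contain direct products. G.~Baumslag, M.~Bridson, C.~Miller and H.~Short \cite{BBMS} found subgroups with unsolvable membership and conjugacy problems in products of two hyperbolic groups, and Bridson \cite{Bri} found such subgroups in right-angled Artin groups and mapping class groups. Inside hyperbolic groups, non-hyperbolic finitely presented subgroups were discovered by N.~Brady \cite{Bra}, and many more are now known \cite{IMM} \cite{LP} \cite{IMN}. These are kernels of homomorphisms to $\Z$, so membership in them is decidable. There are also free subgroups with Ackermannian distortion \cite{BDR}, but this distortion is still recursive. To our knowledge, it has remained open whether a finitely presented subgroup of a hyperbolic group can have unsolvable membership problem, or unsolvable conjugacy problem.

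Our first theorem answers both questions.

\begin{theo}\label{theo;decision}
There exist a torsion-free hyperbolic group $G$ of cohomological dimension $3$, and a finitely presented subgroup $P<G$, such that the membership problem for $P$ in $G$ and the conjugacy problem of $P$ are both unsolvable. In particular, the distortion of $P$ in $G$ has no recursive upper bound.
\end{theo}

For the conjugacy problem, the dimension is optimal: by a theorem of S.~Gersten \cite{Ge}, the finitely presented subgroups of a hyperbolic group of cohomological dimension $2$ are hyperbolic.

Theorem \ref{theo;decision} comes from a hyperbolic substitute for fibre products. Recall that a group is of type $F_3$ if it has a classifying space with finite $3$-skeleton.

\begin{theo}\label{theo;main}
Every group of type $F_3$ has a subgroup $Q$ of finite index with the following property. There is a compact non-positively curved $3$-dimensional cube complex, with hyperbolic fundamental group $G$, and there is an epimorphism $\psi:G\to Q\times Q$, such that the preimage of the diagonal is finitely presented.
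\end{theo}

Our use of an acylindrical splitting follows F.~Dahmani's construction of relatively hyperbolic groups with a prescribed parabolic subgroup \cite{Dpar}. He starts from an amalgam whose boundary is disconnected by the parabolic points. For each generator of the parabolic group, he attaches a new vertex group that links a component to its translate by this generator. The splitting is acylindrical, so a combination theorem applies, and an induction on word length shows that all the components are linked.

Our argument is analogous, with relations in the place of components. We start from a hyperbolic group $H$ mapping onto $Q$, whose kernel has infinitely many relations, indexed by words in the generators of $Q$. For each short word $w$, we attach a vertex group that reduces the relations indexed by $wv$ to relations indexed by shorter words. The main work, done in Section 2, is to find one vertex group that can do this and still keep the splitting acylindrical. The induction is in Section 3, where we also derive two more consequences.

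\begin{coro}\label{coro;iso}
There exist a hyperbolic group $G'$ and a recursive sequence of finite presentations of subgroups $P_0,P_1,P_2,\dots$ of $G'$, such that no algorithm decides whether $P_n$ is isomorphic to $P_0$.
\end{coro}

\begin{coro}\label{coro;groth}
There exist a residually finite hyperbolic group $G$, and a finitely presented subgroup $P$ of infinite index, such that the inclusion induces an isomorphism of profinite completions $\widehat{P}\to\widehat{G}$.
\end{coro}

Finitely presented pairs as in Corollary \ref{coro;groth} were first constructed by Bridson and Grunewald \cite{BG}, in a product of two hyperbolic groups. The subgroups that we produce are not normal, and we do not know whether Rips' theorem holds with a finitely presented kernel when the quotient is of type $F_3$. Neither do we know whether a \emph{hyperbolic} subgroup of a hyperbolic group can have unsolvable membership problem.

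\section{About combinations and fibre products}

We collect here the results that we use without proof, and one lemma.

\begin{defi}
A family $H_0,\dots,H_k$ of subgroups of a group $L$ is \emph{malnormal} if $gH_ig^{-1}\cap H_j$ is trivial unless $i=j$ and $g\in H_i$.

A group $N$ is \emph{finitely presented relative to} subgroups $N_1,\dots,N_k$ if the inclusions extend to an epimorphism $N_1*\dots*N_k*F\to N$, with $F$ free of finite rank, whose kernel is the normal closure of a finite set.
\end{defi}

\begin{theo}[\cite{BF}; see also \cite{Ka}, \cite{Dcomb}]\label{theo;comb}
Consider a finite graph of hyperbolic groups, in which each edge group is quasi-convex in the adjacent vertex groups. Assume that, for some $n$, every segment of length $n$ in the Bass-Serre tree has finite stabilizer. Then the fundamental group is hyperbolic.
\end{theo}

We refer to \cite[II.5, II.11]{BH} for the following facts. A finite complex of hyperbolic polygons is locally CAT($-1$) if every cycle in a vertex link has length at least $2\pi$. A complex of Euclidean squares is non-positively curved if its links have girth at least $4$. In both cases, a subcomplex is locally convex provided that each of its links is either the whole ambient link, or a full subgraph of an ambient link with edges of length $\pi/2$. The total space of a graph of non-positively curved cube complexes, glued by local isometries, is a non-positively curved cube complex.

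\begin{theo}[\cite{Ag}, \cite{HW}]\label{theo;agol}
If the fundamental group of a compact non-positively curved cube complex is hyperbolic, then it is residually finite, and each of its quasi-convex subgroups is an intersection of subgroups of finite index.
\end{theo}

\begin{theo}[The 1-2-3 Theorem, \cite{BBMS}, \cite{BHMS}]\label{theo;123}
Let $H_1\to Q$ and $H_2\to Q$ be epimorphisms, with $H_1,H_2$ finitely presented and $Q$ of type $F_3$. If one of the two kernels is finitely generated, then the fibre product $H_1\times_Q H_2$ is finitely presented.
\end{theo}

We need this theorem in the form of an endomorphic presentation, in the sense of \cite{Bar}. Let $H$ be a finitely presented group mapping onto a group $Q$ of type $F_3$, with kernel $N$ generated by a finite set $A$. Let $X$ be a finite generating set of $Q$. Choose a lift $\tilde x\in H$ of each letter $x\in X^{\pm1}$, inverse letters having inverse lifts. Choose also an endomorphism $\phi_x$ of the free group $F(A)$ that induces $n\mapsto \tilde xn\tilde x^{-1}$ on $N$. For a word $w=x_1\dots x_r$, not necessarily reduced, we write
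$$|w|=r,\qquad \tilde w=\tilde x_1\cdots\tilde x_r,\qquad \phi_w=\phi_{x_1}\circ\dots\circ\phi_{x_r},$$
and $\bar w$ is the image of $w$ in $Q$.

\begin{lemma}\label{lem;endo}
There is a finite set $\mathcal R\subset F(A)$ such that the kernel $M$ of $F(A)\to N$ is the normal closure of the elements $\phi_w(\rho)$, for $\rho\in\mathcal R$ and $w$ a word in $X^{\pm1}$.
\end{lemma}

\pf The fibre product $H\times_Q F(X)$ is the semi-direct product $N\rtimes F(X)$. It is presented on $A\cup X$ by the relations $xax^{-1}=\phi_x(a)$, for $x\in X^{\pm1}$ and $a\in A$, together with the elements of $M$. By Theorem \ref{theo;123}, a finite subset $\mathcal R$ of $M$ is enough. We add to $\mathcal R$ the elements $\phi_x\phi_{x^{-1}}(a)a^{-1}$. Let $M'\subset M$ be the normal closure of the $\phi_w(\mathcal R)$. Then $\phi_x$ and $\phi_{x^{-1}}$ induce mutually inverse automorphisms of $N'=F(A)/M'$. The group $N'\rtimes F(X)$ satisfies all the relations of our finite presentation of $N\rtimes F(X)$. Hence $M\subset M'$. \eop

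\section{A hyperbolic group filled by a malnormal family}

The goal of this section is the next proposition. Its second assertion says that certain subgroups barely meet. The third says that they nevertheless carry almost all the relations of a kernel, even when one of them is left out.

\begin{prop}\label{prop;block}
Every finitely presented group has a subgroup $Q$ of finite index with the following property. There are compact non-positively curved square complexes $E$ and $V$, with hyperbolic fundamental groups $H$ and $L$, and epimorphisms $\pi_H:H\to Q$ and $\pi_L:L\to Q$. There are locally convex embeddings of $E$ in $V$, inducing $\iota_0,\dots,\iota_k:H\to L$, with $k\geq2$ and $\pi_L\iota_i=\pi_H$, such that:
\begin{enumerate}
\item the kernels $N_H$ and $N_L$ of $\pi_H$ and $\pi_L$ are finitely generated;
\item $\iota_0(H),\dots,\iota_k(H)$ is a malnormal family of quasi-convex subgroups of $L$;
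\item $N_L$ is finitely presented relative to $\iota_1(N_H),\dots,\iota_k(N_H)$.
\end{enumerate}
\end{prop}

We fix a finite connected simplicial complex $K$ whose fundamental group is the given group. Simplices are always closed.

\subsection{A labelled square complex}

A tuple of vertices of $K$, possibly with repetitions, is \emph{admissible} if it is contained in a simplex. A \emph{type} is a pair $s=((u_0,u_1,u_2,u_3),\epsilon)$, where the quadruple is admissible and $\epsilon\in\{1,2\}$. Assign to the types distinct powers of two, $\gamma(s)$. Choose a prime $p>3$ larger than twice every $\gamma(s)$. We define a square complex $B$, in which the position $a\in\{0,1,2,3\}$ is read cyclically.

\begin{itemize}
\item The vertices are the pairs $(u,a)$, for $u$ a vertex of $K$. We call $u$ the \emph{label}.
\item For each admissible pair $(u,u')$ and each $a$, there are $p$ edges from $(u,a)$ to $(u',a+1)$, numbered by $\Z/p$.
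\item For each type $s=((u_0,\dots,u_3),\epsilon)$ and each $j\in\Z/p$, there is a square with vertices $(u_a,a)$. Its side from $(u_a,a)$ to $(u_{a+1},a+1)$ is the edge number $j+a\gamma(s)$.
\end{itemize}

Sending each vertex to its label, and extending bilinearly over the squares, gives a map $B\to K$. The preimage $B_\sigma$ of a simplex $\sigma$ is the subcomplex \emph{spanned} by the vertices with label in $\sigma$, that is, the union of the cells having only such vertices. Each $B_\sigma$ is connected, and so is $B$.

\begin{lemma}\label{lem;base}
The links of $B$ have girth at least $6$.

Let $u$ be a vertex of a simplex $\sigma$, and let $B'$ be spanned by a set of vertices of $B_\sigma$ containing all those with label $u$. Then every edge of $B'$ lies in a square of $B'$, and every link of $B'$ is non-empty and connected.
\end{lemma}

\pf The link of a vertex $v$ in position $a$ is bipartite. A corner of type $s$ joins an incoming edge, of number $n$ say, to an outgoing edge of number $n+\kappa\gamma(s)$, where $\kappa=-3$ if $a=0$ and $\kappa=1$ otherwise. A corner at $v$ is determined by its type and either of its edges, so consecutive corners on a cycle have different types. A cycle of length $2$ would give $\gamma(s_1)\equiv\gamma(s_2)$ modulo $p$. A cycle of length $4$ would give $\gamma(s_1)+\gamma(s_3)\equiv\gamma(s_2)+\gamma(s_4)$, with $s_1\neq s_2,s_4$. By the choice of $p$ these would be equalities in $\Z$, which is impossible for distinct powers of two.

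Every edge of $B_\sigma$ lies in a square whose two other vertices have label $u$. If the edge is in $B'$, so is the square. Hence, in the link of a vertex $v$ of $B'$, every vertex is adjacent to one of the $2p$ edges that join $v$ to $(u,a\pm1)$. Let $s,s'$ be the two types having the label of $v$ in position $a$, and $u$ in the other positions. Their corners at $v$ arrange these $2p$ edges in a single cycle, because $\kappa(\gamma(s)-\gamma(s'))$ generates $\Z/p$. \eop

\subsection{Thickening}

Sending the four positions, in cyclic order, to the corners of $[-1,1]^2$ defines a map $\xi=(\xi_1,\xi_2):B\to[-1,1]^2$, which is a homeomorphism on each square. We subdivide each square in four, along $\xi_1=0$ and $\xi_2=0$. The subdivision has three kinds of vertices: old vertices, midpoints and centres.

If a space $Y$ maps to $B$, we still write $\xi_i$ for the composed functions, and $Y_\sigma$ for the preimage of a simplex $\sigma$ of $K$. For a non-empty finite set $S$, let $Y[S]$ be the quotient of $Y\times S\times S$ by the relation
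$$(y,s_1,s_2)\sim(y,s_1',s_2')\quad\hbox{if, for $i=1,2$, either $s_i=s_i'$ or $\xi_i(y)=0$}.$$
This is the operation that turns a right-angled Coxeter complex into a building (compare \cite{Bou}). It sends coverings to coverings, and $Y[S][S']=Y[S\times S']$.

The space $B[S]$ is a square complex, tiled by copies of the small squares of the subdivision. It is connected, since it is a union of copies of $B$ that share all the centres. Its link at a vertex above an old vertex is the link in $B$. Above a midpoint or a centre, its link is a complete bipartite graph. Hence $B[S]$ is non-positively curved. We also give it a second metric, in which each small square is a quarter of the regular hyperbolic quadrilateral with angles $\pi/3$. The angle is then $\pi/3$ at the old vertex and $\pi/2$ at the three others. By Lemma \ref{lem;base}, this metric is locally CAT($-1$). Distances and geodesics will refer to it.

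We now apply the Morse theory of \cite{BB}. Let $Y$ be a covering of $B[S]$, and let $u$ be a vertex of a simplex $\sigma$. List as $v_1,\dots,v_r$ the old vertices of $B_\sigma$ whose label is not $u$, and let $B^j$ be the subcomplex of $B$ spanned by $B_u$ and $v_1,\dots,v_j$. To pass from $B^{j-1}$ to $B^j$, we add the missing vertices of the subdivision one at a time: first the centres, then the midpoints, and last $v_j$. In $Y$, a \emph{step} consists in adding all the vertices above one of these, together with the cells whose vertices are now all present. The \emph{descending link} of a vertex is its link just after the step that adds it. No cell contains two vertices added at the same step, so up to homotopy a step attaches a cone on each descending link.

\begin{lemma}\label{lem;morse}
The descending links are the following non-empty connected graphs.
\begin{enumerate}
\item[(i)] Above a centre, the join $S*S$.
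\item[(ii)] Above the midpoint of an edge $e$, the join $S*C$, where $C$ is the set of squares of $B^j$ that contain $e$.
\item[(iii)] Above $v_j$, the link of $v_j$ in $B^j$.
\end{enumerate}
Consequently, $Y_u\subset Y_\sigma$ induces a bijection on components, and is $\pi_1$-surjective on each component.
\end{lemma}

\pf When the centre of a square is added, the midpoints of the two sides that avoid $v_j$ are present, and the two others are not. The descending link comes from the quarter opposite to $v_j$, and the two edges of this quarter at the centre each have one copy for each element of $S$. This gives (i).

When the midpoint of $e=[v_j,v']$ is added, its neighbours already present are $v'$ and the centres of the squares in $C$. The quarters at $v'$ of these squares have their three other vertices present. The half-edge towards $v'$ has one copy for each element of $S$, and the edges towards the centres are not duplicated. This gives (ii).

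When $v_j$ is added, the rest of $B^j$ is present, which gives (iii). By Lemma \ref{lem;base}, $C$ is non-empty, and the link in (iii) is non-empty and connected. \eop

\begin{lemma}\label{lem;cover}
If $Y$ is a connected covering of $B[S]$, then $Y\to K$ factors through a connected covering $K_Y\to K$, in such a way that the preimage in $Y$ of each simplex of $K_Y$ is non-empty and connected. If $Y$ is simply connected, then $K_Y$ is the universal cover of $K$.
\end{lemma}

\pf By Lemma \ref{lem;morse}, for every face $\tau\subset\sigma$ the map $\pi_0(Y_\tau)\to\pi_0(Y_\sigma)$ is a bijection. Take one copy of $\sigma$ for each component of $Y_\sigma$, and glue the copies according to these bijections. This gives $K_Y$. If $Y$ is simply connected, $Y\to K$ lifts to the universal cover of $K$. The lift sends each component of $Y_\sigma$ into one lift of $\sigma$, so it factors through $K_Y$. Thus $K_Y$ is a connected covering of the universal cover. \eop

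In a covering of $B[\{1,2\}]$, an \emph{$i$-region} is a component of $\{\xi_i\neq0\}$. A \emph{region} is a $1$-region or a $2$-region. Note that the sign of $\xi_i$ and the coordinate $s_i\in\{1,2\}$ are constant on each $i$-region.

\begin{lemma}\label{lem;five}
There is a connected finite covering $E$ of $B[\{1,2\}]$ in which every bi-infinite local geodesic meets at least five regions.
\end{lemma}

\pf We work in the universal cover, a CAT($0$) square complex. Each of its hyperplanes is a component of $\{|\xi_i|=1/2\}$ for some $i$, and we assign it to the $i$-region that contains it. An $i$-region $R$ retracts onto $R\cap\{|\xi_i|=1\}$, which is therefore connected. The hyperplanes assigned to $R$ are pairwise disjoint, and each is joined to this connected set by an arc that avoids the others. So none of them separates two others, and at most two of them separate two given points. The number of hyperplanes separating two points tends to infinity with their distance. Hence there is $\ell$ such that every geodesic of length $\ell$ meets at least five regions.

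The closure of a region $R$ is a subcomplex whose links are whole links, or stars in complete bipartite graphs. It is therefore convex, and the stabilizer $\Gamma_R$ of $R$ acts cocompactly on it and is quasi-convex. The deck transformations $g\notin\Gamma_R$ with $d(R,gR)\leq\ell$ form finitely many double cosets $\Gamma_Rg_j\Gamma_R$. There are finitely many orbits of regions. By Theorem \ref{theo;agol}, there is a normal subgroup $\Gamma'$ of finite index such that $g_j\notin\Gamma_R\Gamma'$, for all $j$ and all $R$ in a set of representatives. Then $\Gamma'$ misses these double cosets. In the corresponding covering $E$, distinct regions at distance at most $\ell$ have distinct images. \eop

From now on we replace $K$ by the finite covering $K_E$, and we set $Q=\pi_1(K)$. Thus every $E_\sigma$ is connected. The steps and the descending links of Lemma \ref{lem;morse} are unchanged: we only look at one component at a time.

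\subsection{Polynomial sections}

Choose a finite field $\F_q$ large enough to give distinct values $z(R)\in\F_q$ to the regions $R$ of $E$. Set
$$V=E[\F_q].$$
This is a covering of $B[\{1,2\}\times\F_q]$. Each $V_\sigma=E_\sigma[\F_q]$ is connected, since $E_\sigma$ is connected and contains a centre.

A polynomial $f$ over $\F_q$ defines a section of the projection $V\to E$, by
$$\iota_f(y)=\bigl(y,\ f(z(R_1)),\ f(z(R_2))\bigr),$$
where $R_i$ is the $i$-region containing $y$. When $\xi_i(y)=0$ there is no such region, and the corresponding coordinate is irrelevant. This is a combinatorial embedding. It is bijective on the links above old vertices. At the other vertices, it embeds a complete bipartite graph in another one, with full image. Hence $\iota_f(E)$ is locally convex for both metrics.

Let $\iota_1,\dots,\iota_k$ be the sections given by the polynomials of degree at most $3$, so that $k=q^4$. Let $\iota_0$ be the section given by $z^4$. The two properties we need are those of a Reed--Solomon code: two of these polynomials agree at no more than four points, and $\iota_1,\dots,\iota_k$ take arbitrary values on any four regions.

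Fix a vertex $u$ of $K$, and base points in $E_u$ and $V_u$. Using paths in $V_u$ to join base points, we get homomorphisms $\iota_i$ from $H=\pi_1(E)$ to $L=\pi_1(V)$. They commute with the homomorphisms $\pi_H,\pi_L$ to $Q$ induced by the maps to $K$.

\begin{lemma}\label{lem;maln}
The subgroups $\iota_0(H),\dots,\iota_k(H)$ are quasi-convex and form a malnormal family.
\end{lemma}

\pf The lifts of the $\iota_i(E)$ to the CAT($-1$) universal cover of $V$ are convex, and this gives quasi-convexity. Suppose that a non-trivial element of $L$ preserves two distinct lifts. Its unique axis lies in both. Distinct lifts of the same section are disjoint, so these are lifts of sections $\iota_f,\iota_g$ with $f\neq g$. The axis projects to a bi-infinite local geodesic of $E$ on which $\iota_f=\iota_g$. Then $f-g$ vanishes at $z(R)$ for every region $R$ that this geodesic meets. By Lemma \ref{lem;five} it has five roots, although its degree is at most $4$. \eop

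\begin{lemma}\label{lem;local}
Let $u'$ be a vertex of a simplex $\sigma$. The kernel of $\pi_1(V_{u'})\to\pi_1(V_\sigma)$ is normally generated by the images, under $\iota_1,\dots,\iota_k$, of the loops of $E_{u'}$ that are null-homotopic in $E_\sigma$.
\end{lemma}

\pf We perform the steps from $u'$ to $\sigma$ simultaneously in $E$ and in $V$. Let $y$ be a vertex added to $V$, and let $x$ be its image in $E$. We claim that the fundamental group of the descending link of $y$ is normally generated by the images of the loops in the descending link of $x$, under those of $\iota_1,\dots,\iota_k$ that pass through $y$.

In case (iii) of Lemma \ref{lem;morse}, some section passes through $y$, and it maps one descending link isomorphically onto the other. In case (i), the descending link of $x$ is $\{1,2\}*\{1,2\}$. Its four vertices are edges of $E$ lying in four different regions, and all the sections pass through $y$. By interpolation, we obtain all the cycles
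$$\{(1,\alpha),(2,\beta)\}*\{(1,\alpha'),(2,\beta')\},\qquad \alpha,\beta,\alpha',\beta'\in\F_q.$$
In case (ii), prescribing the value on the one region that contains $x$ makes the section pass through $y$. Prescribing two more values gives any of the subgraphs $\{(1,\alpha),(2,\beta)\}*C$.

The claim now follows from a remark on joins. Suppose that two finite sets $S,S'$ are the vertex sets of connected graphs, and fill in $S*S'$ the cycles $\{s_1,s_2\}*\{s'_1,s'_2\}$ for which both pairs are edges of these graphs. The result is simply connected. Indeed, for an edge $\{s'_1,s'_2\}$, all the paths $s'_1,s,s'_2$ become homotopic, because the graph on $S$ is connected. So these cycles become trivial for arbitrary $s_1,s_2$. Using the graph on $S'$ in the same way, all the $4$-cycles become trivial, and they generate. We apply this with the complete bipartite graph on $\{1,2\}\times\F_q$ and the complete graph on $C$.

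Each step is $\pi_1$-surjective, in $E$ and in $V$. By the claim, the kernel of a step in $V$ is normally generated by images of loops that are killed by the same step in $E$. In the previous stage of $E$, each of these loops is freely homotopic to a loop of $E_{u'}$. The lemma follows by induction on the steps. \eop

\subsection{The kernels}

Let $\tilde K$ be the universal cover of $K$. Let $\hat E$ and $\hat V$ be the coverings of $E$ and $V$ pulled back from it, and let $\tilde E$ be the universal cover of $E$. In this subsection $\sigma$ and $\tau$ are simplices of $\tilde K$, and $u$ stands for a lift of the base vertex. The spaces $\hat E_\sigma$ and $\hat V_\sigma$ are copies of the compact connected spaces considered above. The sections lift to maps $\hat E\to\hat V$ over $\tilde K$.

It follows that $\hat E$ and $\hat V$ are connected. So $\pi_H$ and $\pi_L$ are onto, with kernels $N_H=\pi_1(\hat E)$ and $N_L=\pi_1(\hat V)$. By Lemma \ref{lem;cover}, each $\tilde E_\sigma$ is connected. Hence $\pi_1(\hat E_u)\to N_H$ is onto, and in the same way $\pi_1(\hat V_u)\to N_L$ is onto. In particular, both kernels are finitely generated.

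Let $J_\sigma$ be the normal subgroup of $\pi_1(\hat V_\sigma)$ generated by the images, under $\iota_1,\dots,\iota_k$, of the loops of $\hat E_\sigma$ that are null-homotopic in $\hat E$.

\begin{lemma}\label{lem;global}
The kernel of $\pi_1(\hat V_u)\to N_L$ is $J_u$.
\end{lemma}

\pf The kernel clearly contains $J_u$. Let $u'$ be a vertex of $\sigma$. The epimorphism $\pi_1(\hat V_{u'})\to\pi_1(\hat V_\sigma)$ has its kernel in $J_{u'}$, by Lemma \ref{lem;local}. It maps $J_{u'}$ onto $J_\sigma$, because $\pi_1(\hat E_{u'})\to\pi_1(\hat E_\sigma)$ is onto. Therefore, for all $\tau\subset\sigma$, the inclusion induces an isomorphism
$$\pi_1(\hat V_\tau)/J_\tau\longrightarrow\pi_1(\hat V_\sigma)/J_\sigma.$$
Let $C_\sigma\to\hat V_\sigma$ be the regular covering associated to $J_\sigma$. Its restriction to $\hat V_\tau$ is isomorphic to $C_\tau$.

By definition of $J_\sigma$, the map $\tilde E_\sigma\to\hat V_\sigma$ given by $\iota_1$ lifts to $C_\sigma$. Choose a lift $j_\sigma$ for every $\sigma$. Since $\tilde E_\tau$ is non-empty and connected, and the coverings are regular, there is a unique isomorphism from $C_\tau$ to the restriction of $C_\sigma$ that carries $j_\tau$ to the restriction of $j_\sigma$. By uniqueness, these isomorphisms are compatible with composition. The subcomplexes $\hat V_\sigma$ cover $\hat V$, and $\hat V_\sigma\cap\hat V_{\sigma'}=\hat V_{\sigma\cap\sigma'}$. So the $C_\sigma$ glue together into a covering of $\hat V$ that restricts to $C_u$. A loop of $\hat V_u$ that is null-homotopic in $\hat V$ must then lift to a loop of $C_u$, which means that it belongs to $J_u$. \eop

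{\it End of the proof of Proposition \ref{prop;block}. } The groups $H$ and $L$ are hyperbolic, since $E$ and $V$ are compact and locally CAT($-1$). The first assertion was proved above, and the second is Lemma \ref{lem;maln}. By Lemma \ref{lem;global}, $N_L$ is obtained from the free product of the finitely presented group $\pi_1(\hat V_u)$ with $k$ copies of $N_H$ as follows: for each $i\geq1$, and each element $a$ of a finite generating set of $\pi_1(\hat E_u)$, identify $\iota_i(a)$ with the image of $a$ in the $i$-th copy. This proves the third assertion. $\square$

\section{Fibre products inside hyperbolic groups}

We now start from a group of type $F_3$, and we take $Q,H,L$ and $\iota_0,\dots,\iota_k$ from Proposition \ref{prop;block}. The group $Q$ is of type $F_3$ as well. We use the notation of Lemma \ref{lem;endo} for the epimorphism $\pi_H$ and its kernel $N_H$.

\subsection{Passing through $L$ costs a bounded length}

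Let $\Lambda$ be the free group on $k+1$ copies $A_0,\dots,A_k$ of $A$ and a further finite set $A'$. For $m\in F(A)$, we write $m_i$ for its copy in $F(A_i)$. By Proposition \ref{prop;block}(3), for a suitable $A'$ there is an epimorphism $\Lambda\to N_L$, sending $a_i$ to $\iota_i(a)$ for $0\leq i\leq k$, whose kernel $\K$ is normally generated by a finite set $\mathcal S$ and by the $m_i$, for $m\in M$ and $i\geq1$. Here the letters of $A_0$ are redundant generators, and $\mathcal S$ includes relations expressing them in terms of the others.

Let $\K_n$ be the normal closure in $\Lambda$ of $\mathcal S$ and of the elements
$$\phi_v(\rho)_i,\qquad \rho\in\mathcal R,\quad |v|\leq n,\quad 1\leq i\leq k.$$
By Lemma \ref{lem;endo}, $\K$ is the increasing union of the $\K_n$.

\begin{lemma}\label{lem;drift}
There is an integer $c\geq0$ such that $\phi_v(\rho)_0\in\K_{|v|+c}$, for every word $v$ and every $\rho\in\mathcal R$.
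\end{lemma}

\pf For $x\in X^{\pm1}$, the element $\iota_0(\tilde x)\iota_i(\tilde x)^{-1}$ belongs to $N_L$. Represent it by $n_{x,i}\in\Lambda$, with $n_{x,0}=1$. Define an endomorphism $\Phi_x$ of $\Lambda$ by
$$\Phi_x(a_i)=n_{x,i}\,\phi_x(a)_i\,n_{x,i}^{-1},$$
and by sending each letter of $A'$ to a word representing its conjugate by $\iota_0(\tilde x)$. Then $\Phi_x$ induces the conjugation by $\iota_0(\tilde x)$ on $N_L$, so it maps $\K$ into itself.

Choose $c$ so that $\K_c$ contains the finitely many elements $\rho_0$, for $\rho\in\mathcal R$, and the finite sets $\Phi_x(\mathcal S)$. Since $\Phi_x(\phi_v(\rho)_i)$ is conjugate to $\phi_{xv}(\rho)_i$, we have $\Phi_x(\K_n)\subset\K_{n+1}$ for all $n\geq c$. Moreover $\Phi_x(\phi_v(\rho)_0)=\phi_{xv}(\rho)_0$. The lemma follows by induction on $|v|$. \eop

\subsection{One vertex group for each short word}

{\it Proof of Theorem \ref{theo;main}. } Let $W$ be the set of words in $X^{\pm1}$ of length at most $c+1$. Consider the graph of groups with one central vertex, of group $H$, and one vertex for each $w\in W$, whose group is a copy $L^w$ of $L$. A superscript $w$ will indicate objects in this copy. The vertex $w$ is joined to the central vertex by $k+1$ edges, numbered from $0$ to $k$. The edge number $i$ has group $H$. It maps to the central group by the identity, and to $L^w$ by $\iota_i$. The fundamental group is
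$$G=\bigl\langle\, H,\ L^w,\ t_{w,i}\ \bigm|\ t_{w,1}=1,\quad t_{w,i}\,h\,t_{w,i}^{-1}=\iota_i(h)^w\ \ (h\in H)\,\bigr\rangle.$$

In the Bass-Serre tree, every segment of length $3$ has an interior vertex whose stabilizer is conjugate to some $L^w$. By malnormality, the segment has trivial stabilizer. Theorem \ref{theo;comb} shows that $G$ is hyperbolic. It is the fundamental group of the cube complex obtained by joining $E$ to copies of $V$ by cylinders $E\times[0,1]$, and this complex is compact, $3$-dimensional and non-positively curved.

Define $\psi:G\to Q\times Q$ to be $(\pi_H,1)$ on $H$ and $(\pi_L,1)$ on each $L^w$, with
$$\psi(t_{w,0})=(1,\bar w^{-1}),\qquad \psi(t_{w,i})=(1,1)\quad\hbox{for $i\geq1$}.$$
The relations are respected, and $\psi$ is onto because $W$ contains $X$. Let $P$ be the preimage of the diagonal.

Every vertex or edge stabilizer in the Bass-Serre tree is mapped by $\psi$ onto $Q\times1$. Its product with $P$ is therefore all of $G$, and its intersection with $P$ is its intersection with $\ker\psi$. Thus $P$ acts on the tree with the same quotient graph as $G$, with vertex groups $N_H$ and $N_L^w$, and with edge groups $N_H$. As stable letters we can take $s_{w,i}=t_{w,i}$ for $i\geq1$, and $s_{w,0}=t_{w,0}\tilde w^{-1}$, which all belong to $P$. So $P$ is the quotient of the free product of $N_H$, the groups $N_L^w$ and the free group on the $s_{w,i}$, by the relations
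\begin{equation}\label{eq;edges}
s_{w,1}=1,\qquad s_{w,i}\,a\,s_{w,i}^{-1}=a_i^w\quad(i\geq1),\qquad s_{w,0}\,\phi_w(a)\,s_{w,0}^{-1}=a_0^w,
\end{equation}
for $w\in W$ and $a\in A$.

Let $\bar P$ be the finitely presented group whose generators are $A$, the bases of the free groups $\Lambda^w$, and the $s_{w,i}$, and whose relations are (\ref{eq;edges}), the sets $\mathcal S^w$, and the $\phi_v(\rho)$ for $\rho\in\mathcal R$ and $|v|\leq c$. We show, by induction on $|v|$, that every $\phi_v(\rho)$ is trivial in $\bar P$.

Assume that this holds for $|v|\leq n$, where $n\geq c$. By the middle relations in (\ref{eq;edges}), the subgroup $\K_n^w$ has trivial image in $\bar P$, for every $w\in W$. Let $v$ be a word of length $n+1$, and write $v=wv'$ with $|w|=c+1$ and $|v'|=n-c$. The last relations in (\ref{eq;edges}) give
$$s_{w,0}\ \phi_w\bigl(\phi_{v'}(\rho)\bigr)\ s_{w,0}^{-1}=\phi_{v'}(\rho)_0^w.$$
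By Lemma \ref{lem;drift}, the right hand side belongs to $\K_n^w$. Hence $\phi_v(\rho)=\phi_w(\phi_{v'}(\rho))$ is trivial in $\bar P$, which completes the induction.

It follows that $M$ and all the $\K^w$ are trivial in $\bar P$. These are the defining relations of $N_H$ and of the $N_L^w$. Therefore $\bar P=P$, and $P$ is finitely presented. $\square$

\subsection{Decision problems}

D.~Collins and C.~Miller \cite{CM} constructed a group with a finite $2$-dimensional classifying space and unsolvable word problem. We apply Theorem \ref{theo;main} to it. The subgroup $Q$ is then torsion-free, and its word problem is unsolvable. The deduction of the first two problems follows the pattern of \cite{BBMS}.

\smallskip
{\it Proof of Theorem \ref{theo;decision}. } An element $h$ of $H$ belongs to $P$ if and only if $\pi_H(h)=1$. So the membership problem for $P$ is unsolvable. Since $G$ has solvable word problem, a recursive bound on the distortion of $P$ would solve the membership problem by a finite search.

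The group $G$ is torsion-free and hyperbolic, and $\ker\psi$ is non-trivial, since it contains $t_{w,2}$. Let $\langle y\rangle$ be a maximal cyclic subgroup of $G$ that meets $\ker\psi$ non-trivially. It is malnormal, and it is the centralizer of $y$. As $Q\times Q$ is torsion-free, $y$ belongs to $\ker\psi$.

For every $g\in G$, the element $gyg^{-1}$ lies in $\ker\psi$, hence in $P$. Using the word problem of $G$, we can find by enumeration a word for it in the generators of $P$. It is conjugate to $y$ in $P$ if and only if $g\in P\langle y\rangle=P$. A solution to the conjugacy problem of $P$ would therefore solve the membership problem.

In particular, $P$ is not hyperbolic. The cohomological dimension of $G$ is at most $3$ by construction, and it is equal to $3$ by \cite{Ge}. \eop

{\it Proof of Corollary \ref{coro;iso}. } We keep $G$, $P$ and $y$ as above. For $n=7$ and $n=11$, let
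$$T_n=\langle\, a,b\mid a^n=b^n=(ab)^n=1\,\rangle.$$
This is a cocompact Fuchsian group, and it fixes a vertex whenever it acts on a tree without inversion \cite[I.6]{Se}. Its non-trivial torsion elements have order $n$. Since it has no involution, its maximal infinite cyclic subgroups are malnormal. Identify one of them with $\langle y\rangle$, and set
$$G'=T_7*_{\langle y\rangle}G*_{\langle y\rangle}T_{11}.$$
This group is hyperbolic, by Theorem \ref{theo;comb}.

For $g\in G$, let $P_g$ be the subgroup generated by $T_7$, $P$ and $gT_{11}g^{-1}$. Since $P$ contains $y$ and $gyg^{-1}$, normal forms in $G'$ give
$$P_g=T_7*_{\langle y\rangle}P*_{\langle gyg^{-1}\rangle}gT_{11}g^{-1}.$$
A finite presentation of $P_g$ can thus be computed from a word for $g$. If $g\in P$, then $P_g$ is equal to the group $P_e$ associated to the identity $e$.

Conversely, assume that $P_g$ is isomorphic to $P_e$. Then $P_g$ contains a copy of $T_7$ and a copy of $T_{11}$ with a common non-trivial element $h$. In the Bass-Serre tree of $P_g$, each copy fixes a vertex. By the orders of torsion elements, these vertices are of type $T_7$ and $T_{11}$ respectively. The element $h$ fixes the segment between them. By malnormality, no interior vertex of this segment has type $T_7$ or $T_{11}$. So the segment has length $2$, with a middle vertex of type $P$. Hence, for some $g'\in P$, the subgroups $\langle y\rangle$ and $g'g\langle y\rangle(g'g)^{-1}$ intersect non-trivially. Since $\langle y\rangle$ is malnormal in $G$, we get $g'g\in\langle y\rangle$, and so $g\in P$.

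Thus $P_g\simeq P_e$ if and only if $g\in P$. It remains to enumerate the words in the generators of $G$, starting with the empty word. \eop

\subsection{Profinite completions}

{\it Proof of Corollary \ref{coro;groth}. } We apply Theorem \ref{theo;main} to Higman's group \cite{Hi}. It is infinite, it has no proper subgroup of finite index, and it is acyclic with a finite classifying space \cite{DV}. So $Q$ is Higman's group itself, and $P$ has infinite index in $G$. The group $G$ is residually finite by Theorem \ref{theo;agol}. We have to show that, for every finite group $D$, the restriction ${\rm Hom}(G,D)\to{\rm Hom}(P,D)$ is bijective.

We first recall an argument from \cite{PT} and \cite{BG}: if $N$ is a finitely generated normal subgroup of a group $\Gamma$, with quotient $Q$, then ${\rm Hom}(\Gamma,D)\to{\rm Hom}(N,D)$ is bijective. Since $Q$ has no non-trivial finite quotient, $N$ and $\Gamma$ have the same image under any homomorphism to $D\times D$, and this gives injectivity. For surjectivity, note that any homomorphism $N\to D$ factors through $N/I$, for a characteristic subgroup $I$ of finite index. The centralizer of $N/I$ in $\Gamma/I$ has finite index, so it maps onto $Q$, with central kernel. This central extension splits, because $H_1(Q;\Z)=H_2(Q;\Z)=0$. Hence $\Gamma/I=N/I\times Q$, and the homomorphism extends.

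Now take a homomorphism $P\to D$. Its restrictions to $N_H$ and to the $N_L^w$ extend uniquely to $H$ and to the $L^w$. The formulas $t_{w,i}=s_{w,i}$, for $i\geq1$, and $t_{w,0}=s_{w,0}\tilde w$ then determine the images of the stable letters. Each edge relation of $G$ asks that two homomorphisms $H\to D$ be equal. They are equal on $N_H$ by (\ref{eq;edges}), hence on $H$. So the homomorphism extends to $G$, in exactly one way. $\square$

\end{document}
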